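\documentclass[12pt, a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\ep{\varepsilon}
\def\RR{{\mathbb{R}}}
\def\PP{{\mathbb{P}}}
\def\EE{{\mathbb{E}}}
\def\E{{\mathcal{E}}}
\def\F{{\mathcal{F}}}

\begin{document}

\title[Volume growth and non-local diffusion]{\bf Volume growth and
conservation of mass for non-local diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study when a nonlocal diffusion on a noncompact space loses no mass at
infinity. First, we prove that Grigor'yan's volume test
$\int^\infty r\,dr/\log V(r)=\infty$, known for local diffusions and for
graphs, holds for every regular symmetric Dirichlet form without killing.
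For general jump kernels the admissible growth had been $e^{Cr\log r}$.
Next, we bound the rate of escape of the associated process in terms of the
volume, with the best constant. Finally, we prove the corresponding test
for the local and the nonlocal $p$-Laplacian.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the conservation of mass for nonlocal diffusion on a
noncompact space.

Let $u(x,t)$ be the density of a population with respect to a measure $m$
on a space $X$. Suppose that its members jump from $x$ into $dy$ at rate
$J(x,dy)$, and that the measure $J(dx,dy)=J(x,dy)\,m(dx)$ is symmetric.
Then
\begin{equation}\label{model}
u_t(x,t)=\int_X\big(u(y,t)-u(x,t)\big)\,J(x,dy).
\end{equation}
When $X$ is a bounded domain of $\RR^N$ and $J$ is an integrable
convolution kernel, this is the Neumann problem with zero flux studied by
Cort\'azar, Elgueta, Rossi and Wolanski \cite{CERW}, and the total mass is
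constant by Fubini's theorem. If the rates are unbounded, an individual may
leave every compact set in finite time. There is then a flux through
infinity, although none was prescribed. The problem is to exclude this
knowing only the volume of balls.

We work in a setting that contains both \eqref{model} and the heat
equation. Let $X$ be a locally compact separable metric space and $m$ a
Radon measure with full support. Let $(\E,\F)$ be a regular symmetric
Dirichlet form on $L^2(X,m)$ without killing part, see \cite{FOT}. For
quasi-continuous versions of $u,v\in\F$,
\begin{equation}\label{form}
\E(u,v)=\int_X d\Gamma(u,v)+\frac12\iint
\big(u(x)-u(y)\big)\big(v(x)-v(y)\big)\,J(dx,dy).
\end{equation}
Here $J$ is a symmetric measure and $\Gamma$ is the energy measure of the
strongly local part. We write $\Gamma(u)=\Gamma(u,u)$, so that
$\Gamma(u)=|\nabla u|^2m$ for $u_t=\Delta u$. The form is
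{\it conservative}, or stochastically complete, if its semigroup satisfies
$P_t1=1$. Equivalently, $\int P_tu_0\,dm=\int u_0\,dm$ for all
$u_0\in L^1$.

The role of the distance to a point is played by a continuous function
$\rho:X\to[0,\infty)$. We assume that the sets $B_r=\{\rho<r\}$ are
relatively compact and that $(r-\rho)_+\in\F$ for every $r$. Then
$\Gamma(\rho)$ is defined by locality. We set
$$
V(r)=m(B_r),\qquad \delta(x,y)=|\rho(x)-\rho(y)|,
$$
and impose the usual condition that $\rho$ be adapted to the form: for some
constant $\Lambda$,
\begin{equation}\label{adapted}
\Gamma(\rho)(dx)+\int_{y\in X}\min\{1,\delta(x,y)^2\}\,J(dx,dy)\le
\Lambda\,m(dx).
\end{equation}

Our first result is the following volume test.

\begin{teo}\label{teo.mass}
Assume \eqref{adapted}. If
\begin{equation}\label{test}
\int_1^\infty\frac{r\,dr}{\log(2+V(r))}=\infty,
\end{equation}
then $(\E,\F)$ is conservative.
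\end{teo}

For the heat equation on a complete manifold this is a theorem of
Grigor'yan \cite{G}, which Sturm \cite{St} extended to strongly local
forms. Its proof goes through a uniqueness class for the parabolic
equation, and that uniqueness class is false in the presence of jumps
\cite{H1}. For general jump kernels, Grigor'yan, Huang and Masamune
\cite{GHM} and Masamune, Uemura and Wang \cite{MUW} reached the condition
$$
\liminf_{r\to\infty}\frac{\log V(r)}{r\log r}<\infty .
$$
Faster growth is allowed in \cite{S1} under further restrictions on the
jumps near infinity. On graphs, \eqref{test} was shown to be sufficient by
Folz \cite{Fo}, by Huang \cite{H2} and, under minimal assumptions, by
Huang, Keller and Schmidt \cite{HKS}. These proofs replace the edges by
intervals or subdivide them. To our knowledge the case of a general kernel
had remained open. Observe that \eqref{test} allows
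$\log V(r)\sim r^2\log r$.

Next, we ask how fast an individual can travel. Let $(Y_t,\PP_x)$ be the
Hunt process of the form and $\tau_R$ its exit time from $B_R$. Since
constants now matter, we replace \eqref{adapted} by
\begin{equation}\label{intrinsic}
\Gamma(\rho)(dx)+\frac12\int_{y\in X}\delta(x,y)^2\,J(dx,dy)\le m(dx).
\end{equation}
For the heat equation this says that $|\nabla\rho|\le1$. No bound on the
length of the jumps is required.

\begin{teo}\label{teo.escape}
Let $F\in C^1([0,\infty))$ be convex with $F'(0)>0$, and set
$$
\Phi(R)=\int_0^R\frac{dr}{F'(r)}.
$$
Assume \eqref{intrinsic}, $V\le e^F$ and $\Phi(\infty)=\infty$. Then for
$m$-almost every $x$, $\PP_x$-almost surely,
\begin{equation}\label{escape}
\liminf_{R\to\infty}\frac{\tau_R}{\Phi(R)}\ge1
\qquad\mbox{and}\qquad
\limsup_{t\to\infty}\frac{\Phi(\rho(Y_t))}{t}\le1 .
\end{equation}

For each such $F$ the constant $1$ is optimal, even among pure jump forms.
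If instead $\Phi(\infty)<\infty$, there is a pure jump form that satisfies
\eqref{intrinsic} and $V\le e^F$ and is not conservative.
\end{teo}

By convexity, $\Phi(\infty)=\infty$ if and only if
$\int^\infty r\,dr/F(r)=\infty$. Hence the last statement shows that
\eqref{test} is sharp. As an example, let $V(r)\le Ce^{ar^\gamma}$. Then
\eqref{escape} gives
$$
\limsup_{t\to\infty}\frac{\rho(Y_t)^{2-\gamma}}{t}\le a\gamma(2-\gamma)
\quad\mbox{if }1\le\gamma<2,\qquad
\limsup_{t\to\infty}\frac{\log\rho(Y_t)}{t}\le2a\quad\mbox{if }\gamma=2 .
$$

One may compare this with Brownian motion on a complete manifold, for which
Hsu and Qin \cite{HQ} found the order of the escape rate, up to
constants, for every $V$ satisfying \eqref{test}. Their result was carried
over to a class of graphs in \cite{HS}, and escape rates for jump processes
are studied in \cite{S2}. Sharp constants were obtained by Vir\'ag \cite{V}
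for discrete time walks on graphs of polynomial or exponential growth.
Theorem \ref{teo.escape} concerns only bounds on $V$ that are at least
exponential. For superexponential bounds its constant seems to be new even
for Brownian motion.

Finally, we consider nonlinear diffusion. Let $p>1$. We treat two operators
$L$, each defined weakly by a form $\E$ on a class of functions $W$.

\begin{itemize}
\item[a)] {\it The $p$-Laplacian.} Here $X$ is a complete Riemannian
manifold, $m$ is its volume, $\rho$ is the distance to a point,
$W=W^{1,p}_{loc}(X)$ and
$$
\E(u,\varphi)=\int_X|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\,dm .
$$

\item[b)] {\it The nonlocal $p$-Laplacian}, see \cite{AMRT}. Here $(X,m)$
is a measure space, $\rho\ge0$ is measurable with $V(r)<\infty$ for all
$r$, the measure $J(dx,dy)=J(x,dy)m(dx)$ is $\sigma$-finite and symmetric,
and $\int\min\{1,\delta(x,y)^p\}J(x,dy)\le\Lambda$. The class $W$ consists
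of the bounded measurable $u$ with
$\iint_{B_R\times X}|u(x)-u(y)|^pJ(dx,dy)<\infty$ for all $R$, and
$$
\E(u,\varphi)=\frac12\iint|u(x)-u(y)|^{p-2}\big(u(x)-u(y)\big)
\big(\varphi(x)-\varphi(y)\big)\,J(dx,dy).
$$
\end{itemize}

We say that $Lu\ge c$ in $\{u>k\}$ if
$-\E(u,\varphi)\ge c\int\varphi\,dm$ for every bounded nonnegative
$\varphi\in W$ that vanishes in $\{u\le k\}$ and outside some $B_R$. The
nonlinear counterpart of conservation of mass is the following weak maximum
principle at infinity.

\begin{teo}\label{teo.p}
In either of the settings {\rm a)} and {\rm b)}, assume that
\begin{equation}\label{test.p}
\int_1^\infty\Big(\frac{r}{\log(2+V(r))}\Big)^{\frac1{p-1}}dr=\infty .
\end{equation}
If $u\in W$ is bounded above and $Lu\ge c>0$ in $\{u>k\}$, then $u\le k$
almost everywhere.
\end{teo}

On manifolds this principle was known when
$\liminf r^{-p}\log V(r)<\infty$, see \cite{PRS} and the account in
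\cite{BMPR}. Condition \eqref{test.p} is weaker, and it is the one
suggested by rotationally symmetric examples. Grigor'yan's argument is
linear and parabolic, and we know of no earlier proof for $p\ne2$.

The proofs share the use of strips with \cite[Section 4]{CERW}. There, a solution
driven by a singular exterior flux is estimated by cutting the domain into
strips. Each strip acts as a prescribed flux for the region behind it, and
a definite factor, a power of the remaining time, is gained at every
crossing. We use strips to estimate the solution $v$ of the resolvent equation
in $B_R$ that is driven from outside $B_R$. Counting jumps leads to bounds
like $t^n/n!$, which cannot compensate a volume larger than
$e^{Cr\log r}$. The new point is to measure the gain in $L^q$ and to let
$q$ grow from strip to strip. For large $q$ the factor gained by
$\int v^q$ is as good as for the Laplacian, even when $v^q$ changes by many
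orders of magnitude in a single jump. H\"older's inequality then passes
from one exponent to the next, at a cost given by the volume.

Testing with large powers is a familiar device for local operators
\cite{PRS}, and the local version of Lemma \ref{lema.strip}, with its
constant, is close to the growth estimates of \cite{ACR}. The change of
exponents is in the spirit of Moser's iteration. The removal of long jumps
is standard, see \cite{GHM}, \cite{MUW}.

\medskip

{\bf Organization of the paper.} Section \ref{sect-strips} contains the
estimate across one strip and its iteration. We prove conservation of mass
in Section \ref{sect-mass}, obtain the rate of escape and its optimality in
Section \ref{sect-escape}, and treat the nonlinear operators in Section
\ref{sect-p}.

\section{Decay across strips.}\label{sect-strips}

The results of this section hold for the form \eqref{form}, in which case
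$p=2$, and for the forms in a) and b). We put $\mu=\Gamma(\rho)$ in the
first case, $\mu=|\nabla\rho|^pm$ and $J=0$ in case a), and $\mu=0$ in case
b). In all cases
$$
\nu(dx)=\frac12\int_{y\in X}\delta(x,y)^p\,J(dx,dy).
$$
Throughout the section we assume that, for some $d\ge1$,
\begin{equation}\label{H}
\mu+\nu\le m\qquad\mbox{and}\qquad\delta\le d\quad J\mbox{-a.e.}
\end{equation}

For $q\ge2p$ we write
$$
\bar q=q-p+1\ge\frac q2,\qquad
\kappa=\Big(\frac{p-1}{\bar q}\Big)^{p-1}\Big(\frac qp\Big)^p\le2^{p-1}q .
$$
Maximizing in $\ell$ one finds
\begin{equation}\label{young}
\ell^{p-1}(q\sigma-\bar q\ell)\le\kappa\,\sigma^p
\qquad\mbox{for all }\ell,\sigma\ge0 .
\end{equation}
When $p=2$ we have $\kappa=q^2/(4(q-1))$.

In the next definition $v$ belongs to $W$ in cases a) and b). For the form
\eqref{form} we require $1-v\in\F$, and $\E(v,\varphi)$ means
$-\E(1-v,\varphi)$, which is again given by \eqref{form}.

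\begin{defi}
Let $\lambda>0$. A function $0\le v\le1$ is a $\lambda$-subsolution in
$B_R$ if
\begin{equation}\label{sub}
\E(v,\varphi)+\lambda\int_Xv^{p-1}\varphi\,dm\le0
\end{equation}
for every $\varphi=v^{\bar q}\zeta(\rho)^q$ with $q\ge2p$ and
$0\le\zeta\in C^1_c([0,R))$.
\end{defi}

We begin with the contribution of a single jump. The important feature of
\eqref{sharp} is that the exponential factor does not contain $q$.

\begin{lema}\label{lema.jump}
For $q\ge2p$ and $a,b,\xi,\eta\ge0$ let
$$
D=|b-a|^{p-2}(b-a)\big(a^{\bar q}\xi^q-b^{\bar q}\eta^q\big).
$$
If $\xi,\eta>0$ and $\sigma=|\log(\xi/\eta)|$, then
\begin{equation}\label{sharp}
D\le\kappa\,e^{2(p-1)\sigma}\sigma^p\,\frac{(a\xi)^q+(b\eta)^q}{2}.
\end{equation}
In all cases,
\begin{equation}\label{crude}
D\le16^p\,q\,|\xi-\eta|^p\max\{\xi,\eta\}^{q-p}(a^q+b^q).
\end{equation}
\end{lema}

\begin{proof}
By symmetry we may assume that $b>a$, and we may also assume that $D>0$.
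Then $A=a^{\bar q}\xi^q$ is larger than $B=b^{\bar q}\eta^q$. In particular
$a>0$ and $\xi>\eta$.

Let $\eta>0$ and put $\ell=\log(b/a)$. Since
$q\sigma-\bar q\ell=\log(A/B)>0$, we have $\ell\le2\sigma$. The
logarithmic mean is at most the arithmetic mean, so
$$
A-B\le\frac{A+B}{2}\,(q\sigma-\bar q\ell).
$$
Also $b-a\le b\ell$. Using \eqref{young} we get
$$
D\le\kappa\,\sigma^p\,\frac{b^{p-1}A+b^{p-1}B}{2}
=\kappa\,\sigma^p\,\frac{e^{(p-1)\ell}(a\xi)^q+(b\eta)^q}{2},
$$
and \eqref{sharp} follows.

If $\eta\ge\xi/2$, then $\sigma\le\log2$ and $\sigma\le2(\xi-\eta)/\xi$, so
\eqref{crude} is a consequence of \eqref{sharp}. If $\eta<\xi/2$, then
$D\le b^q\xi^q\le2^p(\xi-\eta)^p\xi^{q-p}b^q$.
\end{proof}

Now we estimate a subsolution behind a strip in terms of the flux that it
receives from the outer part of the strip.

\begin{lema}\label{lema.strip}
Let $q\ge2p$ and $0<\alpha\le1$ be such that
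$$
\theta:=\lambda-\kappa\,e^{2(p-1)\alpha d}\alpha^p>0 .
$$
Let $r>0$, $r'\ge r+3d$, and let $v$ be a $\lambda$-subsolution in
$B_{r'}$. Then
\begin{equation}\label{strip}
\int_{B_r}v^q\,dm\le\frac{Cq}{\theta}\,e^{-q\alpha(r'-r-3d)}
\int_{B_{r'}}v^q\,dm,
\end{equation}
where $C$ depends only on $p$.
\end{lema}

\begin{proof}
Put $r_*=r'-2d$. Take $\chi\in C^1$ with $0\le\chi\le1$, $|\chi'|\le2$,
$\chi=1$ in $[0,r_*]$ and $\chi=0$ in $[r_*+1,\infty)$. Let
$$
\zeta(t)=e^{-\alpha(t-r)}\chi(t),\qquad\zeta_*=e^{-\alpha(r'-r-3d)}.
$$
Then $\zeta\ge1$ in $[0,r]$, and
\begin{equation}\label{tail}
\zeta\le\zeta_*,\qquad|\zeta'|\le3\zeta_*\qquad\mbox{in }[r_*-d,\infty).
\end{equation}
Write $z=\zeta(\rho)$, $\varphi=v^{\bar q}z^q$ and
$I=\int(vz)^q\,dm<\infty$. By \eqref{sub}, $\lambda I\le-\E(v,\varphi)$.

We look first at the local part. On a manifold, \eqref{young} with
$\ell=z|\nabla v|$ and $\sigma=v|\nabla z|$ gives
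$$
-|\nabla v|^{p-2}\nabla v\cdot\nabla\varphi
\le v^{\bar q-1}z^{q-p}\,\ell^{p-1}(q\sigma-\bar q\ell)
\le\kappa\,v^qz^{q-p}|\nabla z|^p .
$$
For the form \eqref{form}, the chain rule \cite[Theorem 3.2.2]{FOT} and the
Cauchy--Schwarz inequality for $\Gamma$ give in the same way
$$
-d\Gamma(v,\varphi)=-(q-1)v^{q-2}z^q\,d\Gamma(v)
-q\,v^{q-1}z^{q-1}\,d\Gamma(v,z)\le\kappa\,v^qz^{q-2}\,d\Gamma(z).
$$
In $\{\rho\le r_*\}$ we have $|\zeta'(\rho)|=\alpha z$, and elsewhere we
use \eqref{tail}. Hence the local part of $-\E(v,\varphi)$ is at most
\begin{equation}\label{part1}
\kappa\,\alpha^p\int(vz)^q\,d\mu+3^p\kappa\,\zeta_*^q\int_{B_{r'}}v^q\,d\mu .
\end{equation}

The nonlocal part of $-\E(v,\varphi)$ is $\frac12\iint D\,J(dx,dy)$, where
$D$ is as in Lemma \ref{lema.jump} with $a=v(x)$, $b=v(y)$, $\xi=z(x)$ and
$\eta=z(y)$. We split the jumps into two classes.

For the jumps that stay inside $\{\rho\le r_*\}$ we have
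$\sigma=\alpha\,\delta(x,y)\le\alpha d$. By \eqref{sharp} and the symmetry
of $J$, they contribute at most
\begin{equation}\label{part2}
\kappa\,e^{2(p-1)\alpha d}\alpha^p\int(vz)^q\,d\nu .
\end{equation}

The remaining jumps carry the flux. Both of their endpoints satisfy
$\rho>r_*-d$. Moreover $D=0$ unless one endpoint satisfies $\rho<r_*+1$,
and then both lie in $B_{r'}$. By \eqref{crude} and \eqref{tail}, these
jumps contribute at most
\begin{equation}\label{part3}
2\cdot48^p\,q\,\zeta_*^q\int_{B_{r'}}v^q\,d\nu .
\end{equation}

Adding \eqref{part1}, \eqref{part2} and \eqref{part3}, and using
$\mu+\nu\le m$, we obtain
$\theta I\le Cq\,\zeta_*^q\int_{B_{r'}}v^q\,dm$. Since $z\ge1$ in $B_r$,
this proves \eqref{strip}.
\end{proof}

\begin{rem}\label{rem.norms}
Suppose that $V\le e^F$ at the radii under consideration, and set
$$
\|v\|_{q,r}=\Big(e^{-F(r)}\int_{B_r}v^q\,dm\Big)^{1/q}.
$$
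The measure $e^{-F(r)}m|_{B_r}$ has mass at most one. Therefore
$\|v\|_{q,r}$ is nondecreasing in $q\ge1$, and it is at most $1$. In this
notation \eqref{strip} reads
\begin{equation}\label{step}
\|v\|_{q,r}^q\le\frac{Cq}{\theta}
\exp\Big\{F(r')-F(r)-q\alpha(r'-r-3d)\Big\}\,\|v\|_{q,r'}^q .
\end{equation}
\end{rem}

To iterate \eqref{step} we need exponents that do not decrease. The next
lemma provides suitable strips.

\begin{lema}\label{lema.radii}
Assume \eqref{test.p}. There are radii $r_n\ge1$ with $r_{n+1}\ge2r_n$, and
a nondecreasing sequence of positive numbers $s_n\to\infty$, such that
$$
V(r_n)\le e^{s_nr_n}\qquad\mbox{and}\qquad
\sum_nr_n\,s_n^{-1/(p-1)}=\infty .
$$
\end{lema}

\begin{proof}
Let $\beta=1/(p-1)$. For $k\ge0$ put
$$
\sigma_k=2^{-k}\max\big\{\log(2+V(2^k)),\,2^{kp}\big\},\qquad
a_k=2^k\Big(\frac{2^k}{\log(2+V(2^k))}\Big)^\beta .
$$
Since $V$ is nondecreasing, \eqref{test.p} implies $\sum a_k=\infty$. As
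$2^k\sigma_k^{-\beta}=\min\{a_k,1\}$, we also have
$\sum2^k\sigma_k^{-\beta}=\infty$.

Because $\sigma_k\to\infty$, there are infinitely many $k$ such that
$\sigma_k\le\sigma_j$ for all $j\ge k$. Call them $k_0<k_1<\dots$, and set
$r_n=2^{k_n}$ and $s_n=\sigma_{k_n}$. If $k_{n-1}<k\le k_n$, then
$\min_{j\ge k}\sigma_j$ is attained at some $k_i$ with $i\ge n$, so that
$\sigma_k\ge s_n$. Hence
$$
\sum_{k_{n-1}<k\le k_n}2^k\sigma_k^{-\beta}\le2\,r_n\,s_n^{-\beta},
$$
and the result follows by summing in $n$.
\end{proof}

We can now show that a flux applied far away is not felt in bounded sets.

\begin{prop}\label{prop.decay}
Assume \eqref{H} and \eqref{test.p}, and fix $\lambda>0$. For each $R$ let
$v_R$ be a $\lambda$-subsolution in $B_R$. Then, for every $r>0$,
$$
\int_{B_r}v_R\,dm\to0\qquad\mbox{as }R\to\infty .
$$
\end{prop}

\begin{proof}
Take $r_n$ and $s_n$ from Lemma \ref{lema.radii} and put $F(r_n)=s_nr_n$.
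Define $c_0>0$ by $2^{p+2}c_0^{p-1}=\lambda/4$. In the strip between $r_n$
and $r_{n+1}$ we use
$$
\alpha_n=c_0\,s_{n+1}^{-1/(p-1)},\qquad q_n=\frac{8s_{n+1}}{\alpha_n}.
$$
Then $\alpha_n\to0$, the sequence $q_n$ is nondecreasing and tends to
infinity, and $\kappa\alpha_n^p\le2^{p-1}q_n\alpha_n^p=\lambda/4$.
Moreover $q_n$ is a constant times $s_{n+1}^{p/(p-1)}$. Thus there is $n_0$
with $r_{n_0}\ge r$ such that for $n\ge n_0$ we have $q_n\ge2p$,
$\alpha_n\le1$, $\theta\ge\lambda/2$ and
$$
r_{n+1}-r_n-3d\ge\frac38\,r_{n+1},\qquad
\frac{Cq_n}{\theta}\le e^{s_{n+1}r_{n+1}}.
$$
If $r_{n+1}\le R$, the factor in \eqref{step} is then at most
$e^{(1+1-3)s_{n+1}r_{n+1}}$. Taking $q_n$-th roots and using Remark
\ref{rem.norms},
$$
\|v_R\|_{q_n,r_n}\le e^{-\alpha_nr_{n+1}/8}\,\|v_R\|_{q_{n+1},r_{n+1}}.
$$
Therefore, whenever $r_N\le R$,
$$
\|v_R\|_{1,r_{n_0}}\le\|v_R\|_{q_{n_0},r_{n_0}}\le
\exp\Big(-\frac{c_0}{8}\sum_{n=n_0+1}^Nr_n\,s_n^{-1/(p-1)}\Big).
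$$
The right hand side tends to zero as $N\to\infty$.
\end{proof}

\section{Conservation of mass.}\label{sect-mass}

In this section we prove Theorem \ref{teo.mass} and apply it to the Neumann
problem in unbounded domains.

For an open set $B$ let $\F_B$ be the closure of $\F\cap C_c(B)$ in $\F$.
We denote by $P^B_t$ and $G^B_\lambda$ the semigroup and the resolvent of
$(\E,\F_B)$, and we extend their values by zero outside $B$. We recall from
\cite[Section 4.4]{FOT} that $P_t^B\le P_t$, that $\F_B$ contains every
element of $\F$ that vanishes outside a compact subset of $B$, and that
$P^{B_R}_t1(x)=\PP_x(\tau_R>t)$ for almost every $x\in B_R$.

The subsolutions that we need are the solutions driven by the value $1$
outside a ball.

\begin{lema}\label{lema.vR}
The function $v_R=1-\lambda G_\lambda^{B_R}1$ is a $\lambda$-subsolution in
$B_R$.
\end{lema}

\begin{proof}
The function $g=\lambda G^{B_R}_\lambda1$ belongs to $\F_{B_R}$, satisfies
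$0\le g\le1$, and
$$
\E(g,\varphi)=\lambda\int(1-g)\varphi\,dm\qquad\mbox{for }\varphi\in\F_{B_R}.
$$
This is \eqref{sub} with equality. It remains to check that
$\varphi=(1-g)^{q-1}\zeta(\rho)^q$ is in $\F_{B_R}$. The functions
$(1-g)^{q-1}-1$ and $\zeta(\rho)^q$ are obtained from $g$ and $(R-\rho)_+$
by composition with Lipschitz functions that vanish at zero. So they belong
to the algebra $\F\cap L^\infty$, and $\varphi\in\F$. Finally, $\varphi$
vanishes outside a compact subset of $B_R$.
\end{proof}

Next we remove the long jumps.

\begin{lema}\label{lema.long}
Let $J^1$ be the restriction of $J$ to $\{\delta>d\}$, and assume that its
marginal is $k\,m$ with $k\le M$ for a constant $M$. Let $\E^0$ be given by
\eqref{form} with $J-J^1$ in place of $J$. Then $(\E^0,\F)$ is a regular
Dirichlet form, and its semigroups satisfy the following.
\begin{itemize}
\item[i)] If $P^0_t1=1$ for all $t$, then $P_t1=1$ for all $t$.
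\item[ii)] $P^B_t1\ge e^{-Mt}P^{0,B}_t1$ for every open set $B$.
\end{itemize}
\end{lema}

\begin{proof}
Define $K$ by $\int g\,Kf\,dm=\iint g(x)f(y)\,J^1(dx,dy)$. This operator
preserves positivity and has norm at most $M$ in $L^2$. Like the
semigroups, it extends to bounded functions by monotone convergence, and
$K1=k$. We have
$$
\E(f,g)=\E^0(f,g)+\int(kf-Kf)\,g\,dm .
$$
Hence $\E^0\le\E\le\E^0+2M\|\cdot\|_2^2$, so $\E^0$ is closed and regular
on $\F$, with the same spaces $\F_B$. It is Markovian by \eqref{form}.

The generators are related by $L=L^0-M+Q$, where $Q=K+M-k$ preserves
positivity and $Q1=M$. The perturbation series gives
$$
P_t=e^{-Mt}\sum_{n\ge0}S_n(t),\qquad S_0(t)=P^0_t,\qquad
S_{n+1}(t)=\int_0^tP^0_{t-s}\,Q\,S_n(s)\,ds .
$$
All the terms preserve positivity. If $P^0_t1=1$, then
$S_n(t)1=(Mt)^n/n!$, which proves i). The same expansion holds in $B$ with
$1_BQ1_B$ in place of $Q$, and its first term gives ii).
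\end{proof}

\begin{proof}[Proof of Theorem \ref{teo.mass}]
By \eqref{adapted}, Lemma \ref{lema.long} applies with $d=1$ and
$M=\Lambda$. So we may assume that $\delta\le1$ $J$-almost everywhere.
Dividing $\E$ by $\Lambda$, which only changes the unit of time, we may
assume \eqref{H}. Let $G_1$ be the resolvent of $(\E,\F)$ at $\lambda=1$,
and let $v_R$ be as in Lemma \ref{lema.vR}. Then
$$
0\le1-G_11\le v_R .
$$
Condition \eqref{test} is \eqref{test.p} with $p=2$, so Proposition
\ref{prop.decay} shows that $G_11=1$. Since $P_t1\le1$ is nonincreasing in
$t$, this means that $P_t1=1$ for all $t$.
\end{proof}

Here is a consequence for the zero flux problem in an arbitrary open set.
The jumps from $x$ may have any length up to the order of $|x|$.

\begin{coro}
Let $\Omega\subset\RR^N$ be open and put $\langle x\rangle=20+|x|$. Let
$J(x,y)=J(y,x)\ge0$ be measurable, vanish for
$|x-y|>\langle x\rangle/2$, and satisfy
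$$
\int_\Omega|x-y|^2J(x,y)\,dy\le
C\langle x\rangle^2\log\langle x\rangle\,\log\log\langle x\rangle .
$$
Then the problem $u_t=\int_\Omega J(x,y)(u(y,t)-u(x,t))\,dy$, defined by
the closure of its form on the compactly supported Lipschitz functions on
$\overline\Omega$, conserves mass.
\end{coro}

\begin{proof}
Take $X=\overline\Omega$, let $m$ be Lebesgue measure on $\Omega$, and let
$\rho(x)=(\log\langle x\rangle/\log\log\langle x\rangle)^{1/2}$. If
$J(x,y)>0$, then $\langle y\rangle$ is comparable to $\langle x\rangle$, so
$$
\delta(x,y)^2\le\frac{C|x-y|^2}
{\langle x\rangle^2\log\langle x\rangle\,\log\log\langle x\rangle}.
$$
This gives \eqref{adapted}. Moreover $\log(2+V(r))\le Cr^2\log r$ for large
$r$, so \eqref{test} holds.
\end{proof}

\section{The rate of escape.}\label{sect-escape}

In this section we prove Theorem \ref{teo.escape}. We iterate \eqref{step}
again, but now all the strips have the same width and we keep track of the
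constants.

\begin{prop}\label{prop.exit}
Assume \eqref{intrinsic} and $V\le e^F$, with $F$ as in Theorem
\ref{teo.escape}. Fix $r_0>0$ and $0<\ep<1/5$. If $T=\Phi(R)$ is large
enough, then
\begin{equation}\label{exit}
\int_{B_{r_0}}\PP_x\big(\tau_R\le(1-5\ep)T\big)\,m(dx)\le
e^{F(r_0)}\big(e^{-\ep T^{1/4}}+2T^{-1/3}\big).
\end{equation}
\end{prop}

\begin{proof}
Put
$$
d=T^{2/3},\qquad h=T^{3/4},\qquad\lambda=T^{-3/4}.
$$
By \eqref{intrinsic}, Lemma \ref{lema.long} applies with $M=2d^{-2}$, and
the truncated form $\E^0$ satisfies \eqref{H}. Let
$v=1-\lambda G^{0,B_R}_\lambda1$. By Lemma \ref{lema.vR}, it is a
$\lambda$-subsolution for $\E^0$ in $B_R$.

Let $r_n=r_0+nh$. Since $R\ge F'(0)T$, for large $T$ there is $N\ge1$ with
$r_N\le R<r_{N+1}$. Set
$$
s_n=\frac{F(r_{n+1})-F(r_n)}{h},\qquad q_n=\frac{s_n^2}{\lambda},\qquad
\alpha_n=\frac{2(1-\ep)\lambda}{s_n}.
$$
By convexity $s_n\ge F'(0)$ and $q_n$ is nondecreasing. As $T\to\infty$ we
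have $d/h\to0$, and $q_n\to\infty$, $\alpha_nd\to0$ uniformly in $n$.
Hence, for large $T$, Lemma \ref{lema.strip} applies in every strip, with
$$
\theta=\lambda\Big(1-\frac{q_n}{q_n-1}\,(1-\ep)^2e^{2\alpha_nd}\Big)
\ge\ep\lambda .
$$
Also, for large $T$,
$$
6sd+\log\frac{Cs^2}{\ep\lambda^2}\le\ep sh\qquad\mbox{for all }s\ge F'(0).
$$
So the logarithm of the factor in \eqref{step} is at most
$$
\log\frac{Cs_n^2}{\ep\lambda^2}+s_nh-2(1-\ep)s_n(h-3d)\le-(1-3\ep)s_nh .
$$
Dividing by $q_n$ and using Remark \ref{rem.norms} we obtain
$$
\|v\|_{q_n,r_n}\le e^{-(1-3\ep)\lambda h/s_n}\,\|v\|_{q_{n+1},r_{n+1}}
\qquad\mbox{for }0\le n<N .
$$
Since $s_n\le F'$ in $[r_{n+1},r_{n+2}]$, for large $T$ we have
$$
\sum_{n=0}^{N-1}\frac h{s_n}\ge\Phi(r_{N+1})-\Phi(r_1)\ge
T-\frac{r_0+h}{F'(0)}\ge(1-\ep)T .
$$
We conclude that
\begin{equation}\label{laplace}
e^{-F(r_0)}\int_{B_{r_0}}v\,dm\le\|v\|_{q_0,r_0}\le e^{-(1-4\ep)\lambda T}.
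\end{equation}

Finally we return to the exit time. The function $1-P^{0,B_R}_t1$ is
nonnegative and nondecreasing in $t$, so
$$
v=\int_0^\infty\lambda e^{-\lambda s}\big(1-P^{0,B_R}_s1\big)\,ds\ge
e^{-\lambda t}\big(1-P^{0,B_R}_t1\big).
$$
Together with Lemma \ref{lema.long} ii), this gives
$$
\PP_x(\tau_R\le t)\le e^{\lambda t}v(x)+2d^{-2}t
$$
for almost every $x\in B_R$. Taking $t=(1-5\ep)T$ and using
\eqref{laplace} we get \eqref{exit}.
\end{proof}

\begin{proof}[Proof of \eqref{escape}]
Define $R_k$ by $\Phi(R_k)=k^4$. Along this sequence the right hand side of
\eqref{exit} is summable. By the Borel--Cantelli lemma, for almost every
$x\in B_{r_0}$ we have $\PP_x$-almost surely $\tau_{R_k}>(1-5\ep)k^4$ for
all large $k$. Now $\tau_R$ is nondecreasing in $R$ and
$(k+1)^4/k^4\to1$. Letting $\ep\to0$ and $r_0\to\infty$ along sequences we
obtain the first inequality. The second one follows from it, because
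$\rho(Y_t)<R$ for $t<\tau_R$.
\end{proof}

We turn to optimality, for which birth and death chains are enough.

\begin{prop}\label{prop.sharp}
Let $F\in C^1([0,\infty))$ be convex with $F'(0)>0$, and let $\ep>0$. There
are a pure jump form on $X=\{0,1,2,\dots\}$ satisfying \eqref{intrinsic}
and $V\le e^F$, and radii $r_N\to\infty$, such that
\begin{equation}\label{mean}
\EE_0\,\tau_{r_N}\le\frac\ep2\coth\Big(\frac\ep2\Big)\,\Phi(r_N).
\end{equation}
\end{prop}

\begin{proof}
Define $r_n$ by $F(r_n)=F(0)+\ep n$. By convexity $h_n=r_{n+1}-r_n$ is
nonincreasing. For a constant $A>0$ let
$$
\rho(n)=r_n,\qquad c_n=\frac{Ae^{\ep n}}{h_n},\qquad
m(n)=\frac12\big(c_{n-1}h_{n-1}^2+c_nh_n^2\big),
$$
where the term with index $-1$ is omitted. Let $\E$ be the closure of
$\sum_nc_n(u(n+1)-u(n))^2$ on finitely supported functions. Then
\eqref{intrinsic} holds with equality. For $r_n<r\le r_{n+1}$ we have
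$V(r)\le Ah_0e^{\ep n}/(1-e^{-\ep})$, which is at most $e^{F(r)}$ if $A$ is
small.

Solving $Lw=-1$ in $\{0,\dots,N-1\}$ with $w(N)=0$ we find
$$
\EE_0\,\tau_{r_N}=\sum_{n<N}\frac1{c_n}\sum_{k\le n}m(k)
=\sum_{n<N}\Big(\frac{h_n^2}{2}+\sum_{k<n}e^{-\ep(n-k)}h_kh_n\Big)
\le\frac12\coth\Big(\frac\ep2\Big)\sum_{k<N}h_k^2 .
$$
By the Cauchy--Schwarz inequality,
$$
h_k^2\le\int_{r_k}^{r_{k+1}}F'\,dr\int_{r_k}^{r_{k+1}}\frac{dr}{F'}
=\ep\big(\Phi(r_{k+1})-\Phi(r_k)\big),
$$
and \eqref{mean} follows.
\end{proof}

If $\Phi(\infty)<\infty$, then \eqref{mean} shows that the chain leaves
every finite set in a finite time, so it is not conservative. If
$\Phi(\infty)=\infty$, Fatou's lemma gives
$$
\EE_0\Big(\liminf_{N\to\infty}\frac{\tau_{r_N}}{\Phi(r_N)}\Big)\le
\frac\ep2\coth\Big(\frac\ep2\Big),
$$
and the right hand side tends to $1$ as $\ep\to0$. Since
$\rho(Y_{\tau_{r_N}})=r_N$, the constant cannot be improved in either
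inequality of \eqref{escape}. This completes the proof of Theorem
\ref{teo.escape}.

\begin{rem}
The constant is attained by a local diffusion. Take $X=[0,\infty)$,
$\rho(r)=r$, $dm=F'(0)e^Fdr$ and $\E(u,u)=\int(u')^2dm$. Then $V\le e^F$
and, by convexity,
$$
\EE_x\tau_R\le\int_0^R\int_s^Re^{F(s)-F(r)}\,dr\,ds\le\Phi(R).
$$
By Fatou's lemma, both inequalities in \eqref{escape} are equalities.
\end{rem}

\section{Nonlinear diffusion.}\label{sect-p}

In this section we prove Theorem \ref{teo.p}. Near the supremum of $u$ the
long jumps amount to a small flux. After discarding them we are in the
situation of Section \ref{sect-strips}.

\begin{proof}[Proof of Theorem \ref{teo.p}]
Suppose that $u^*=\operatorname{ess\,sup}u>k$. We may take $\Lambda\ge1$ in
case b), and we put $\Lambda=1$ in case a). The hypothesis is preserved if
$k$ is increased, so we may assume that
$$
0<\Lambda(u^*-k)^{p-1}\le\frac c2 .
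$$
Let $w=(u-k)_+$ and $v=w/(u^*-k)$. Then $v\in W$, $0\le v\le1$, and $v$ is
not zero almost everywhere.

Let $\varphi=v^{\bar q}\zeta(\rho)^q$ with $q\ge2p$ and
$0\le\zeta\in C^1_c([0,\infty))$. This function is bounded, and it vanishes
in $\{u\le k\}$ and outside a ball. It belongs to $W$; in case b) this is
because
$$
|\varphi(x)-\varphi(y)|\le C\big(|u(x)-u(y)|+\min\{1,\delta(x,y)\}\big).
$$
Hence $-\E(u,\varphi)\ge c\int\varphi\,dm$.

In case a) let $\E^0=\E$. Since $\nabla\varphi=0$ almost everywhere in
$\{u\le k\}$, we have $\E^0(w,\varphi)=\E(u,\varphi)$.

In case b) let $\E^0$ be the form of the jumps with $\delta\le1$. By
symmetry, the other jumps contribute to $-\E(u,\varphi)$ the amount
$$
\int_X\varphi(x)\int_{\{\delta(x,y)>1\}}|u(y)-u(x)|^{p-2}
\big(u(y)-u(x)\big)\,J(x,dy)\,m(dx).
$$
As $u(x)>k$ where $\varphi(x)>0$, this is at most
$\Lambda(u^*-k)^{p-1}\int\varphi\,dm\le\frac c2\int\varphi\,dm$. Moreover
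$\E^0(w,\varphi)\le\E^0(u,\varphi)$. Indeed, the integrands differ only
when exactly one of the two points, say $x$, lies in $\{u>k\}$, and then
$\varphi(y)=0$ and $u(x)-u(y)\ge w(x)-w(y)\ge0$.

In both cases we have obtained
$-\E^0(w,\varphi)\ge\frac c2\int\varphi\,dm$. Since $v\le1$, it follows
that
$$
\Lambda^{-1}\E^0(v,\varphi)+\lambda\int_Xv^{p-1}\varphi\,dm\le0,\qquad
\lambda=\frac{c}{2\Lambda(u^*-k)^{p-1}}.
$$
The form $\Lambda^{-1}\E^0$ satisfies \eqref{H} with $d=1$, and $v$ is a
$\lambda$-subsolution for it in every ball. Proposition \ref{prop.decay}
with $v_R=v$ gives $v=0$ almost everywhere, a contradiction.
\end{proof}

\begin{rem}
Condition \eqref{test.p} is sharp on the logarithmic scale. Consider a
rotationally symmetric manifold with $V'(r)=\exp(r^p(\log r)^\gamma)$ for
large $r$. The radial function
$$
u(r)=\int_0^r\Big(\frac{V(s)}{V'(s)}\Big)^{\frac1{p-1}}ds
$$
solves $Lu=1$, and $V/V'\sim p^{-1}r^{1-p}(\log r)^{-\gamma}$. So $u$ is
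bounded if and only if $\gamma>p-1$, which is exactly the range in which
\eqref{test.p} fails.
\end{rem}

\end{document}
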